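# A counterexample to Jacobson's conjecture on periodic restricted Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jacobson conjectured that a restricted Lie algebra is abelian if every element satisfies $x^{[p]^{n(x)}}=x$ for some $n(x)\ge1$. We construct two-generator counterexamples over every finite field, and we determine exactly the fields over which the conjecture holds.

## 1. Introduction

A restricted Lie algebra is *periodic* if every element $x$ satisfies $x^{[p]^n}=x$ for some $n=n(x)\geq1$. By analogy with his commutativity theorem for rings, Jacobson conjectured that such an algebra is abelian [J, Ch. V, Exercise 16].

Over algebraically closed fields the conjecture holds (see Chwe [C]). Montgomery [M1] confirmed a special case using rings with involution. Premet [P, Corollary 1] proved it for finite-dimensional algebras. Zusmanovich [Z, §2] calls the conjecture the major open problem in this area and records Premet's theorem as the strongest result towards it. I know of no later improvement.

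**Theorem A.** *Let $K_0$ be a field of characteristic $p>0$. A nonabelian periodic restricted Lie algebra over $K_0$ exists if and only if $K_0$ is algebraic over $\mathbb F_p$ and has a finite extension whose degree is not a power of $p$.*

*In that case there is a two-generator example. There is also a finitely generated infinite-dimensional example with no nonzero proper restricted ideal.*

In particular, the conjecture is false over every finite field.

**Method.** The starting point is the idea with which Bahturin and Olshanskii [BO] construct nil restricted Lie algebras, following [BP, OO] for groups. A relator that is a $p$-polynomial in $g$ is centralized by $g$. It therefore produces few relations in an ideal of large finite codimension, while the number of generators grows. Such relators can be imposed one at a time, with a largeness property preserved at each step. Our form of this count is Proposition 5.1.

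The relators $g^{[p]^n}$ of [BO] are compatible with nilpotent quotients. Separable relators are not, and by Premet's theorem no nonabelian finite-dimensional quotient survives in the limit. So at each step we deform a finite-dimensional quotient until $g$ becomes semisimple (§6). We must also avoid creating nonzero solutions of $x^{[p]}=x$, since these are central in a periodic algebra (§7).

Imposing algebraic relations one at a time by deformation is also the outline of the recent characteristic-zero solution of Kurosh's problem for division rings [OA]. There the ground field is enlarged at each step. We use no result from that work.

## 2. Conventions

Let $k=\overline{\mathbb F}_p$. Until §8, $K\subset k$ is a field that has no extension of degree divisible by $p$ and has an extension of some prime degree $\ell$. It is countable, infinite and perfect.

Fix a topological generator $\kappa$ of $\operatorname{Gal}(k/K)$. Let $o$ be the order of $p$ modulo $\ell$. For each positive multiple $m$ of $o$, fix $\sigma_m\in GL_m(\mathbb F_p)$ of order $\ell$ with no nonzero fixed vector.

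**Lemma 2.1.**

(a) *An additive polynomial map $K^n\to K^n$ whose top-degree part is a semilinear bijection is surjective.*

(b) *Let $Y$ be a geometrically irreducible affine $K$-variety with a $K$-automorphism $\sigma$ such that $\sigma^\ell=1$. The points $y\in Y(k)$ with $\kappa y=\sigma y$ are Zariski dense.*

*Proof.* (a) The map is an isogeny. Its fibre over a $K$-point is a nonempty finite affine $\mathbb F_p$-space. The Galois group acts on it through a group of order prime to $p$, so there is a fixed point.

(b) These are the $K$-points of a twisted form of $Y$. Infinite algebraic extensions of finite fields are pseudo algebraically closed, so such points are dense [FJ, Ch. 11]. ∎

Lie algebras, homomorphisms, ideals and modules are restricted and over $K$, unless called *ordinary*. A subscript $k$ denotes extension of scalars. We write $x^p$ for $x^{[p]}$ when there is no ambiguity. General references are [J, SF].

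Let $\Lambda=K[t]$, with $t\lambda=\lambda^pt$, be the ring of additive polynomials. Abelian Lie algebras are $\Lambda$-modules, and finitely generated torsion-free $\Lambda$-modules are free. An element $g$ generates the subalgebra $\Lambda g$. It is *algebraic* if $\dim\Lambda g<\infty$, and *toral* if $g^p=g$. Zero counts as toral.

A *torus* is a finite-dimensional abelian algebra with bijective $p$-map. Every torus is periodic. A finite-dimensional algebra $T$ is a torus if $a^p=0$ has no nonzero solution in $T_k$ [C].

A torus is *anisotropic* if it has no nonzero toral element. The toral elements of $T_k$ form the $\mathbb F_p$-dual of its character group. So $T$ is anisotropic exactly when $\kappa$ fixes no nonzero character. For separable $f$, the characters of $\Lambda/\Lambda f$ are the roots of $f$.

For a Lie algebra $G$, let $R=u(G)$ be its restricted enveloping algebra and $\omega$ the augmentation ideal. Put $H^n(G;M)=\operatorname{Ext}_R^n(K,M)$ and $Z^1(G;M)=\operatorname{Hom}_R(\omega,M)$. The group $H^2(G;M)=\operatorname{Ext}^1_R(\omega,M)$ classifies extensions by $M$, where $M$ has zero bracket and zero $p$-map [H].

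For a subalgebra $E$, put
$$\omega^E=\omega/RE,\qquad H^1(G,E;M)=\operatorname{Hom}_R(\omega^E,M),\qquad H^2(G,E;M)=\operatorname{Ext}_R^1(\omega^E,M).$$
The first group consists of the cocycles vanishing on $E$. The second classifies extensions with a splitting over $E$.

## 3. The inductive statement

Let $F$ be free on $x_1,x_2$. In this section $G$ is a finitely presented quotient of $F$.

### Models

A *model* for $G$ is a complex $C_2\to C_1\twoheadrightarrow\omega$ in which $C_1,C_2$ are finitely generated projective $R$-modules. It need not be exact at $C_1$. Let $Z^1_C(M)$ and $H^2_C(M)$ be the kernel and cokernel of
$$\operatorname{Hom}_R(C_1,M)\to\operatorname{Hom}_R(C_2,M).$$
The functor $H^2_C$ is right exact. There are natural maps $Z^1(G;M)\hookrightarrow Z^1_C(M)$ and $H^2(G;M)\to H^2_C(M)$.

A *finite map* is a homomorphism $\rho:G\to Q$ with $\dim Q<\infty$, not necessarily onto. A finite map $\tilde\rho$ is *nilpotent over* $\rho$ if $\tilde\rho(\ker\rho)$ is $p$-nilpotent. A finite-dimensional module, or a cohomology class with such coefficients, is *$\rho$-local* if it is pulled back along a finite map nilpotent over $\rho$.

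The model is *exact at $\rho$* if the following two conditions hold.

- $Z^1(G;M)=Z^1_C(M)$ for every $\rho$-local $M$.
- Every $\rho$-local class in $H^2(G;M)$ that vanishes in $H^2_C(M)$ is zero.

The same conditions then hold over $k$, by descent to a finite extension of $K$ and restriction of scalars.

### Families

A *family* consists of a homomorphism $\hat\rho:G\to\hat Q$ and a central subalgebra $Z\subset\hat Q$ of finite codimension that is $\Lambda$-free of finite rank. Its *base* is the finite map $\rho:G\to Q=\hat Q/Z$. Put
$$A=u(Z),\qquad B=u(\hat Q),\qquad\mathcal X=\operatorname{Spec}A.$$
Then $\mathcal X$ is a vector group, $Z$ is its space of additive functions, and $B$ is free of finite rank over $A$. The fibres $B_\chi$, for $\chi\in\mathcal X(k)$, are Frobenius algebras.

Let $D\subset\mathcal X$ be the support of $H^2_C(B)$. Thus $\chi\notin D$ if and only if $H^2_C(B_\chi)=0$. Locally off $D$, the map $B\otimes_RC_2\to B\otimes_RC_1$ is split injective.

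The family is *good* if every component of $D$ through $0$ has codimension at least $3$. A finite map is *good* if it is the base of a good family.

**Lemma 3.1.** *Consider a good family with base $\rho$.*

(a) *If $\tilde\rho:G\to\tilde Q$ is nilpotent over $\rho$, then $\rho\times\tilde\rho$ is good.*

(b) *Let $Z'\subset Z$ be a subalgebra of finite codimension with no common zero on $D\setminus\{0\}$. Then $(\hat Q,Z')$ is good.*

*Proof.* (a) Use $\hat Q\times\tilde Q$, whose fibres are $B_\chi\otimes u(\tilde Q)$. Each composition factor of the $G$-module $u(\tilde Q)$ is a $\rho(G)$-module, hence a quotient of $u(Q)$. The module $B_\chi\otimes u(Q)$ is free over $B_\chi$. By right exactness, $D$ does not grow.

(b) The new support is the image of $D$ under the finite map $\mathcal X\to\operatorname{Spec}u(Z')$. ∎

Let $A^\circ,B^\circ$ be the localizations at $0\in\mathcal X$, and put $\Omega=B^\circ\otimes_R\omega$. For $a\in G$ write $da=1\otimes a$. Let $\partial:\Omega\to B^\circ$ be multiplication. Its image lies in the augmentation ideal.

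**Lemma 3.2.** *Suppose the family is good and $C$ is exact at its base. Then*
$$0\to B^\circ\otimes_RC_2\to B^\circ\otimes_RC_1\to\Omega\to0$$
*is exact, and $\Omega$ is reflexive over $A^\circ$. If $\hat\rho$ is injective on a subalgebra $E$, then $\operatorname{Tor}_3^{u(E)}(-,K)=0$. The same holds over $k$.*

*Proof.* The first map is generically injective, hence injective. The surjection from its cokernel to $\Omega$ induces a bijection on homomorphisms into every finite-length $B^\circ$-module, since these modules are local. By Krull's intersection theorem it is an isomorphism.

Thus $\Omega$ is locally free off $D$ and has depth at least $2$ at primes in $D$. So it is reflexive.

As $B^\circ$ is flat over $u(E)$, the module $\Omega$ has flat dimension at most $1$ over $u(E)$. The inclusion of the augmentation ideal of $u(E)$ in that of $B^\circ$ factors through $\Omega$. On $\operatorname{Tor}_2^{u(E)}(M,-)$ this inclusion induces the identity of $\operatorname{Tor}_3^{u(E)}(M,K)$, which is therefore zero. ∎

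### Frames

A *frame* is a subspace $S\subset F$ spanned by $s_1,\dots,s_m$, where each $s_j$ lies in the ordinary subalgebra generated by $x_1,x_2,s_1^p,\dots,s_{j-1}^p$.

Let $L(S)$ be the ordinary subalgebra generated by $x_1,x_2$ and all $s_j^p$. It contains $[F,F]$, and it contains $s$ and $s^p$ for all $s\in S$. Any frame can be enlarged so that $L(S)$ contains a given finite set. We call $S$ a *frame for $G$* if $G$ has defining relators in $L(S)$.

Given a frame for $G$ and a finite map $\rho:G\to Q$, define the *standard family* as follows. In the ordinary enveloping algebra $U(Q)$, put $\xi(a)=a^p-a^{[p]}$, and set
$$B=U(Q)/(\xi(\rho s):s\in S),\qquad Z=\sum_{a\in Q}\Lambda\xi(a),\qquad\hat Q=Q\oplus Z\subset B.$$
By PBW, $B=u(\hat Q)$. Define $\hat\rho(x_j)=\rho(x_j)\in Q\subset\hat Q$. Induction along the frame gives $\hat\rho=\rho$ on $L(S)$, so $\hat\rho$ factors through $G$.

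For the PBW filtration,
$$\operatorname{gr}B=\operatorname{Sym}(Q)/(\rho(s)^p:s\in S).\tag{1}$$
Elements of $\hat Q\setminus\rho(S)$ have non-nilpotent symbols. Hence
$$\text{every algebraic element of }\hat Q\text{ lies in }\rho(S).\tag{2}$$
For a left ideal $\mathfrak b$, the dimension of $\operatorname{Supp}_A(B/\mathfrak b)$ equals that of $\operatorname{gr}B/\operatorname{gr}\mathfrak b$. Indeed, both equal the Gelfand–Kirillov dimension of $B/\mathfrak b$.

**Lemma 3.3.**

(a) *If a good family satisfies $Z\cap(\hat\rho L(S)+[\hat Q,\hat Q])=0$, the standard family of its base is good. Consequently every good map factors through a finite map whose standard family is good.*

(b) *Goodness of the standard family is preserved on composing $\rho$ with an embedding of $Q$ in a finite-dimensional algebra.*

(c) *Among maps in $\operatorname{Hom}(G,Q)$ injective on the image of $S$, goodness of the standard family is a Zariski open condition.*

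*Proof.* (a) Choose a complement to $Z$ containing $\hat\rho L(S)+[\hat Q,\hat Q]$. It is an ordinary subalgebra isomorphic to $Q$. It gives a map $B^{\rm st}\to B$ compatible with $G$, and PBW gives $B=B^{\rm st}\otimes_{A^{\rm st}}A$. So $D$ is the inverse image of $D^{\rm st}$. Since $\mathcal X^{\rm st}$ is smooth, $\operatorname{codim}_0D\le\operatorname{codim}_0D^{\rm st}$.

The space $\hat\rho L(S)+[\hat Q,\hat Q]$ is always finite-dimensional. The hypothesis therefore holds after replacing $Z$ by $t^aZ$ for large $a$.

(b) The new parameter space maps linearly onto the old one, and the new fibres are free over the old ones.

(c) Locally on the scheme of such maps, the spaces $\mathcal X$ form an affine space of constant relative dimension. The sets $D$ are the fibres of the support of a coherent sheaf. Apply upper semicontinuity of fibre dimension along the zero section. ∎

### Stages

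A *stage* $(G,C,S,X,\rho_0)$ consists of $G$, a model $C$, a frame $S$ for $G$, a finite-dimensional subspace $X\subset G$, and a good map $\rho_0$, subject to three conditions.

- **(S1)** $\rho_0$ is injective on $X$.
- **(S2)** $C$ is exact at every good map injective on $X$.
- **(S3)** If $s\ne0$ lies in the image of $S$ in $G$, then $\rho_0(s)$ is not toral.

**Theorem 3.4.** *Given a stage and $g\in G$, there is a stage $(G',C',S',X',\rho_0')$ such that $G'$ is a quotient of $G$, the space $X$ maps injectively into $X'$, and the image of $g$ lies in a torus.*

The proof occupies §§4–7.

## 4. Centralizers

### A maximal quotient

Rename the given frame $S_0$. Enlarge it to a frame $S$ such that the image $L$ of $L(S)$ in $G$ contains $X$ and $g$. Exhaust $L$ by finite-dimensional spaces $X_0\subset X_1\subset\cdots$, where $X_0$ contains $X$ and the images of $s,s^p$ for all $s\in S$.

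Put $\mathfrak k_0=X_0\cap\ker\rho_0$. For $i\ge1$, among the good maps $\rho_i$ with $X_{i-1}\cap\ker\rho_i\subset\mathfrak k_{i-1}$, choose one for which $\mathfrak k_i=X_i\cap\ker\rho_i$ has least dimension.

Call a good map $\rho$ *$i$-deep* if $X_i\cap\ker\rho\subset\mathfrak k_i$. For $i\ge1$, minimality forces equality. In particular $\mathfrak k_1\subset\mathfrak k_2\subset\cdots$. Put
$$G_i=G/(\mathfrak k_i),\qquad H=\varinjlim G_i.$$
Bars denote images in $G_i$ or $H$. The space $\bar X_i=X_i/\mathfrak k_i$ embeds in both. Also $S$ is a frame for $G_i$, and $u(G_i)\otimes_RC$ is a model for $G_i$.

**Lemma 4.1.** *Every finite map nilpotent over an $i$-deep map factors through $G_i$. So does every family with $i$-deep base. The $i$-deep maps are exactly the good maps of $G_i$ injective on $\bar X_i$, and the model of $G_i$ is exact at each of them.*

*Proof.* If $\tilde\rho$ is nilpotent over an $i$-deep $\rho$, then $\rho\times\tilde\rho$ is $i$-deep by Lemma 3.1(a). It therefore kills $\mathfrak k_i$. For a family, apply this to every $\hat Q/t^aZ$. The description of the $i$-deep maps follows.

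An $i$-deep map is injective on $X$, so $C$ is exact at it as a model for $G$. A cocycle of $G$ with local coefficients defines a finite map nilpotent over $\rho$. So does a splitting over $G$ of a local extension. Both descend to $G_i$, which proves exactness. ∎

An *$i$-deep family* will mean a good standard family, for $S$, with $i$-deep base. These exist by Lemma 3.3(a).

**Lemma 4.2.**

(a) *Finitely many elements of $G$ that are independent in $H$ remain independent in every $i$-deep family, once $i$ is large.*

(b) *The equation $a^p=0$ has no nonzero solution in $H_k$.*

(c) *$H$ has no nonzero toral element.*

*Proof.* (a) Choose a basis $(u_j)$ of $\bar L$ modulo $\bar S$. Then $H$ is spanned by $\bar S$ and the $u_j^{p^a}$, $a\geq0$. For large $i$, the base is injective on $\bar S$ plus the span of any given finitely many $u_j$. Now use (1).

(b) A solution lifts to a solution in some $(G_i)_k$. By (a) and Lemma 3.2, $\operatorname{Tor}_3^{k[a]/(a^p)}(k,k)=0$, which is false.

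(c) A toral $x\in H$ lifts to a toral element of some $G_i$. By (a) and (2), $x\in\bar S$. Apply (2) also to the standard family for $S_0$ with the same base $\rho$; it factors through $G_i$ by Lemma 4.1. We get $\rho(x)\in\rho(S_0)$, so $x$ comes from an element $s$ of the image of $S_0$ in $G$. Then $s^p-s\in X_0\cap\mathfrak k_i\subset\ker\rho_0$, and (S3) gives $s=0$. ∎

An $i$-deep map is injective on $\bar X_0$, so it sends no nonzero element of $\bar S$ to a toral element. Thus $G_i$, with its induced model and $S,\bar X_i,\rho_i$, is a stage. By (2),
$$\text{in an }i\text{-deep family, }\hat Q\text{ has no nonzero toral element.}\tag{3}$$

If $g$ is algebraic in $H$, it generates a torus by Lemma 4.2(b). It then does so in some $G_i$, and Theorem 3.4 holds. **From now on, $g$ is not algebraic in $H$.**

### The centralizer of $g$

**Lemma 4.3.** *In an $i$-deep family, let $c\in G_i$ have non-algebraic image. Put*
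$$\theta=c^{-1}dc\in\Omega\otimes\operatorname{Frac}A,\qquad\mathfrak a=\{b\in B:b\theta\in\Omega\}.$$
*If $a\in G_i$ commutes with $c$, then $a\theta=da$, so $\hat\rho(a)\in\mathfrak a$. Moreover, $\operatorname{Supp}(B/\mathfrak a)$ has codimension at most $1$.*

*Proof.* Some additive polynomial in $\hat\rho(c)$ is a nonzero element of $Z$. So $\hat\rho(c)$ is invertible in $B\otimes\operatorname{Frac}A$. If $[a,c]=0$, then $a\,dc=c\,da$, which gives the first claim.

If the support had codimension at least $2$, reflexivity would give $\theta\in\Omega$. This is impossible because $\partial\theta=1$. ∎

Let $P\subset\bar L\subset H$ be the torsion submodule for the action of $\operatorname{ad}g$. Every nonzero polynomial divides a nonzero additive polynomial. So any finite subset of $P$ commutes with some nonzero element of $\Lambda g$, and $P$ is an ordinary subalgebra. Let $E$ be the restricted subalgebra generated by $P$. It contains $g$.

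**Lemma 4.4.** *We have $\dim(P+\bar S)/\bar S=1$, and $E=P+\Lambda g_*$ for any $g_*\in P\setminus\bar S$. Moreover $E$ is abelian, of the form $T_0\oplus\Lambda g_0$, where $T_0$ is an anisotropic torus and $g_0$ is not algebraic. The trivial $E$-module has projective dimension $1$.*

*Proof.* *Size.* Suppose $a,b\in P$ are independent modulo $\bar S$. Choose $0\ne c\in\Lambda g$ commuting with both. For large $i$ these relations hold in $G_i$. In an $i$-deep family, $\hat\rho(c)$ is not algebraic, by (2) and Lemma 4.2(a). By (1), $B/(Ba+Bb)$ has support of codimension at least $2$. This contradicts Lemma 4.3.

The $p$-map sends $P\cap\bar S$ into $P$. Since $g$ is not algebraic, $P\not\subset\bar S$. The first assertion follows.

Every non-algebraic element of $E$ generates a subalgebra meeting $\Lambda g_*$ nontrivially, hence one of finite codimension. Some nonzero $c\in\Lambda g$ is central in $E$. So $E$ is finitely presented and lifts to $G_i$ for large $i$. By (1), it embeds in every $i$-deep family once $i$ is large.

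*Cohomology.* Let $E'\subset E$ be a subalgebra of finite codimension, and take $0\ne c'\in E'\cap\Lambda c$. The ring $u(E')$ is finite free over the central subring $K[c']$. By Lemma 3.2, the trivial module has finite projective dimension.

The quotient $u(E'/\Lambda c')$ is Frobenius. By Rees's change of rings lemma, $\operatorname{Ext}^j_{u(E')}(K,u(E'))$ vanishes for $j\ne1$, and for $j=1$ it is the line of left integrals of this quotient. An element $x$ acts on that line from the right by $\pm\operatorname{tr}\operatorname{ad}x$ [LS]. Hence the projective dimension is $1$, and
$$H^1(E';K)=\operatorname{Ext}^1_{u(E')}(K,u(E'))\otimes_{u(E')}K$$
is one-dimensional if $\operatorname{tr}\operatorname{ad}$ vanishes on $E'$. The traces make sense because the operators have finite rank.

*The traceless part.* Let $E_1\subset E$ be the kernel of $\operatorname{tr}\operatorname{ad}$. Let $E_{j+1}$ be the span of the brackets and $p$-th powers of elements of $E_j$. These are ideals of $E$, and the preceding paragraph gives $\dim E_j/E_{j+1}=1$ inductively.

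Each $E_1/E_j$ is $p$-nilpotent, and it is one-dimensional modulo brackets and $p$-th powers. It is thus generated by one element, so $E_1/\bigcap E_j$ is abelian. The intersection has infinite codimension, so it meets $\Lambda c$ trivially and is finite-dimensional.

Let $T_0$ be the preimage of the torsion submodule of $E_1/\bigcap E_j$. It is a finite-dimensional ideal of $E_1$, hence an anisotropic torus by Lemma 4.2. For $a\in T_0$, the operator $\operatorname{ad}a$ on $E_1$ is semisimple with square zero, so $T_0$ is central. Since $E_1/T_0\cong\Lambda$, the algebra $E_1=T_0\oplus\Lambda g_0$ is abelian.

*Finally, $E=E_1$.* Otherwise choose $x$ with $\operatorname{tr}\operatorname{ad}x=1$. It commutes with the hyperplane $tE_1$ of $E_1$. Hence $E_1=tE_1\oplus Ky$ with $[x,y]=y$. Let $\pi$ be the projection onto $tE_1$. The element $w=x-x^p$ lies in $E_1$ and commutes with $x$, so $w\in tE_1$. For $e\in E_1$,
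$$(x+e)^p-(x+e)=e^p-\pi e-w.$$
Let $V=T_0+\operatorname{span}(g_0,\dots,g_0^{p^a})$ contain $y$ and $w$. By Lemma 2.1(a), the map $e\mapsto e^p-\pi e$ sends $V$ onto $tV$, which contains $w$. So some $x+e$ is toral, contradicting Lemma 4.2(c). ∎

Choose a basis $s_1,\dots,s_r$ of $\bar S$ modulo $P\cap\bar S$. There are $e_1,\dots,e_r\in\Lambda g$ such that
$$\text{the }r^2\text{ elements }[e_a,s_b]\text{ are independent modulo }\bar S+P.\tag{4}$$
Indeed, the $s_b$ generate a free module over $K[\operatorname{ad}g]$ in $\bar L/P$. Take $e_a=g^{p^{n_a}}$ with rapidly increasing $n_a$ and compare degrees.

Fix $i$ so large that $E$ lifts to $G_i$, with $P\subset\bar X_i$ containing the image of $g$, and that (4) holds inside $\bar X_i$. **From now on write $G$ for $G_i$, write $R,\omega,C$ for its enveloping algebra, augmentation ideal and model, and say "deep" for "$i$-deep".**

The module $RE$ is finitely generated projective by Lemma 4.4. Lift $RE\to\omega$ to $C_1$, and put $C_2^E=C_2\oplus RE$. We obtain a complex $C_2^E\to C_1\to\omega^E$. Define
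$$H_E^2(M)=\operatorname{coker}\big(\operatorname{Hom}_R(C_1,M)\to\operatorname{Hom}_R(C_2^E,M)\big).$$
There is a map from the first of the following exact sequences to the second:
$$Z^1(G;M)\to\operatorname{Hom}_R(RE,M)\to H^2(G,E;M)\to H^2(G;M),$$
$$Z^1_C(M)\to\operatorname{Hom}_R(RE,M)\to H^2_E(M)\to H^2_C(M)\to0.$$
A diagram chase gives:

**(R)** *Let $\rho$ be deep. A class in $H^2(G,E;M)$ is zero if its image in $H^2(G;M)$ is $\rho$-local and its image in $H^2_E(M)$ is zero.*

**Lemma 4.5.** *Consider any deep family, and identify $E$ with its image in $\hat Q$.*

(a) *$E\cap Z=\Lambda c$ for some $c\ne0$, and $Z=\Lambda c\oplus Z''$ for a submodule $Z''$.*

(b) *The module $\Omega^E=B^\circ\otimes_R\omega^E$ is torsion-free over $A^\circ$, and the sequence*
$$0\to B^\circ\otimes_RC_2^E\to B^\circ\otimes_RC_1\to\Omega^E\to0$$
*is exact.*

(c) *If $s\in\bar S\setminus E$, then $\rho(s)\notin\rho(E)$, and $ds\ne0$ in $\Omega^E$.*

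*Proof.* We first prove, over $k$:

$(*)$ If $\mathfrak b\supsetneq BE$ is a left ideal, then $B/\mathfrak b$ has support of codimension at least $2$.

The image $I$ of $\operatorname{gr}\mathfrak b$ in
$$\bar A=\operatorname{Sym}(Q/\rho P)/(s_1^p,\dots,s_r^p)$$
is nonzero. For $e\in E$ and $b\in\mathfrak b$, we have $eb-be\in\mathfrak b$. So $I$ is stable under the derivations $\operatorname{ad}\rho(e)$.

The ring $\bar A$ embeds in its localization at the prime $\mathfrak n=(s_1,\dots,s_r)$. By (4), the matrix $([e_a,s_b])$ is invertible there. So the localization of $I$ is stable under derivations $\partial_a$ with $\partial_as_b=\delta_{ab}$.

For a nonzero element of positive $\mathfrak n$-adic order, some $\partial_a$ lowers the order by exactly one, since all exponents of the $s_b$ are less than $p$. Hence $I\not\subset\mathfrak n$. Thus $\dim\bar A/I<\dim\bar A=\dim\mathcal X-1$, proving $(*)$.

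(a) The module $E\cap Z$ is torsion-free of rank one, say $\Lambda c$. By PBW, $B/BE$ is free over $A/(c)$. A proper factor of $c$ over $k$ would contradict $(*)$. So $u(Z/\Lambda c)_k$ is a domain. Hence $Z/\Lambda c$ is torsion-free, and therefore free.

(b) Apply Lemma 4.3 to $c$. By $(*)$, $\mathfrak a=BE$. The map $B^\circ\otimes_RRE=B^\circ E\to\Omega$ is $b\mapsto b\theta$. Its composite with $\partial$ is the inclusion, so it is injective. With Lemma 3.2 this gives exactness.

If $w\in\Omega$ is torsion modulo its image, then $w=b\theta$ for some $b\in B\otimes\operatorname{Frac}A$. But $b=\partial w\in B^\circ$, so $b\in B^\circ\mathfrak a=B^\circ E$.

(c) By (4), $\rho(s)$ does not centralize $\rho(E)$. If $ds=0$ in $\Omega^E$, applying $\partial$ gives $\rho(s)\in u(Q)\rho(E)$. By PBW this means $\rho(s)\in\rho(E)$, a contradiction. ∎

## 5. Covers with few relations

Fix a deep family. Let $Z_*\subset Z$ be a subalgebra with $Z/Z_*$ finite-dimensional and $p$-nilpotent. For a finite Galois-stable subgroup $\Theta\subset\mathcal X(k)$, put
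$$Z_\Theta=\{z\in Z_*:z|_\Theta=0\},\qquad Q_\Theta=\hat Q/Z_\Theta,\qquad O_\Theta=u(Q_\Theta)^*.$$
Then $Z_*/Z_\Theta$ is a torus with character group $\Theta$.

The algebra $O=O_\Theta$ is a truncated polynomial algebra. The algebra $G$ acts on it by derivations, through the transposes of right multiplications. The transposes of left multiplications commute with this action. They give isomorphisms of $G$-modules
$$\operatorname{End}_K(O)\cong O\otimes u(Q_\Theta),\qquad\operatorname{Der}O\cong O\otimes Q_\Theta,\tag{5}$$
with trivial action on the second factors (see [M2, §9.4]).

The next proposition says that the number of obstructions stays fixed as $\Theta$ grows, while their ranks grow like $|\Theta|$.

**Proposition 5.1.** *There are an integer $h$ and dense open sets $\mathcal U_m\subset\mathcal X_k^m$ with the following property. Suppose the entries of a point of $\mathcal U_m$ generate a Galois-stable group $\Theta$. Then:*

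1. *$|\Theta|=p^m$, the function $c$ is injective on $\Theta$, and $(\hat Q,Z_\Theta)$ is good;*
2. *$\dim H_E^2(O_\Theta)=h$;*
3. *for each nonzero $z\in H_E^2(O_\Theta)_k^*$, the form $z(\gamma\cup\gamma')$ on $H^1(G,E;O_\Theta)_k$ has rank at least $p^m-p^h$.*

*Proof.* Replacing $Z$ by $Z_*$ changes neither $B^\circ$ nor the points of $\mathcal X$, and it preserves goodness. So rename $Z_*$ as $Z$, with $A$ and $Q$ changed accordingly, and work over $k$. Let $V=u(Q)$, as a right module, and put
$$\mathcal Z=H^2_E(V^*)^*=\ker(V\otimes_RC_2^E\to V\otimes_RC_1),\qquad h=\dim\mathcal Z.$$

*The natural map $\mathcal Z\to\operatorname{Tor}_1^R(V,\omega^E)\to\operatorname{Tor}_1^R(V,\Omega^E)$ is injective.* The connecting map for Lemma 4.5(b) sends the image of $z$ to its natural image in $V\otimes_RB^\circ\otimes_RC_2^E$. Multiplying the first two factors recovers $z$.

*The module $\operatorname{Tor}_1^R(V,\Omega^E)$ is torsion-free over $A^\circ$.* Make $N=V\otimes_k\Omega^E$ a right $B^\circ$-module, using the coproduct and antipode. It is torsion-free of projective dimension at most $1$ over $A^\circ$. We have
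$$\operatorname{Tor}_1^R(V,\Omega^E)=\operatorname{Tor}_1^R(N,k)\subset N\otimes_R\omega=\operatorname{coker}(N\otimes_RC_2\to N\otimes_RC_1),$$
where the last equality follows from Lemma 3.2.

Off $D$ the last map is locally split injective. So it is injective, and its cokernel is torsion-free off $D$. At primes in $D$, the module $N$ has depth at least $2$, so the cokernel has depth at least $1$. The cokernel thus has no nonzero associated prime.

*Specialization.* Put $M_\chi=B_\chi\otimes_R\omega^E$. Since $G$ is finitely presented, the Tor group above is computed by a complex of finitely generated modules. By generic freeness there is a dense open $\mathcal U\subset\mathcal X\setminus D$ on which the following hold.

- The function $c$ does not vanish.
- The sequence of Lemma 4.5(b) specializes to an exact sequence.
- The spaces $\operatorname{Tor}_1^R(V,M_\chi)$ form a vector bundle, and each $0\ne z\in\mathcal Z$ gives a nonzero section $\chi\mapsto z_\chi$.

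The specialized sequence splits because $B_\chi$ is Frobenius. So $M_\chi$ is projective, and $H_E^2$ vanishes on $B_\chi$-modules.

For a general $h$-tuple in $\mathcal U$, no nonzero $z$ vanishes at all its entries. Define $\mathcal U_m$ by two conditions. Every nontrivial $\mathbb F_p$-combination of the entries must lie in $\mathcal U$, and every independent $h$-tuple of combinations must be general in this sense.

Part 1 follows from Lemma 3.1(b). Also, each $z\ne0$ has $z_\tau\ne0$ for at least $p^m-p^h$ nonzero $\tau\in\Theta$.

We have a grading $O_\Theta=\bigoplus_{\tau\in\Theta}O_\tau$, with $O_\tau=B_\tau^*$ and $O_0=V^*$. This proves part 2.

*Cup products.* Suppose $z_\tau\ne0$. The projective module $M_\tau$ is a summand of a sum of copies of $O_\tau$. So some $\gamma'\in\operatorname{Hom}_R(\omega^E,O_\tau)$ sends $z$ to a nonzero element of $\operatorname{Tor}_1^R(V,O_\tau)$. The dual of this space is
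$$\operatorname{Ext}_R^1(O_\tau,O_0)=H^1(G;\operatorname{Hom}_k(O_\tau,O_0)).$$
Hence $z(\eta\cup\gamma')\ne0$ for some $\eta$ in the latter group.

By (5), $\eta=\sum\gamma_j\otimes b_j$, where $\gamma_j\in H^1(G;O_{-\tau})$ and the $b_j$ are $G$-endomorphisms of $O_\tau$. So $z(\gamma_j\cup b_j\gamma')\ne0$ for some $j$. The central element $c$ of $E$ acts invertibly on $O_{-\tau}$, so $\gamma_j$ has a representative vanishing on $E$.

The form pairs degree $\tau$ only with degree $-\tau$. We have found at least $p^m-p^h$ nonzero blocks, which proves part 3. ∎

## 6. Making the centralizer a torus

**Proposition 6.1.** *There is a deep family whose base maps $E$ onto an anisotropic torus.*

*Proof.* **Step 1: a space of homomorphisms.** Start with any deep family, with $Z=\Lambda c\oplus Z''$. After scaling, $c=t_0+\varphi(g_0)$, where $t_0\in T_0$ and $\varphi$ is monic. By Lemma 2.1(a), adding an element of $T_0$ to $g_0$ makes $t_0=0$.

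Apply Proposition 5.1 with $Z_*=\Lambda c^p\oplus Z''$ and a $K$-rational point of $\mathcal U_m$. Put $O=O_\Theta$ and
$$\psi(x)=\prod_{\tau\in\Theta}(\varphi(x)-c(\tau)),\qquad\deg\psi=p^{n-1}.$$
Since $\dim Q_\Theta=\dim Q+m+1$, and $n-m$ is constant, we can choose $m$ so that
$$o\mid n,\qquad p^m-p^h\ge2h'+2,\qquad\text{where }h'=hp^2(\dim Q_\Theta+2).\tag{6}$$

The element $c^p$ generates $Z_*/Z_\Theta$, because it separates the points of $\Theta$. Subtracting elements of $\Lambda c^p$ from a basis of $Z''$, we may assume $Z''\subset Z_\Theta$. Then $\hat Q_1=\hat Q/Z''$ contains $E$ with finite codimension, and $Q_\Theta=\hat Q_1/\Lambda\psi(g_0)^p$.

For a monic additive polynomial $f$ of degree $p^n$, consider the coalgebra
$$u(\hat Q_1)/u(\hat Q_1)f(g_0).$$
It has a PBW basis of monomials ending in $g_0^j$, with $0\le j<p^n$. In this basis the coproduct is independent of $f$, so its dual is identified with $O$. Right multiplication by $E$ gives a homomorphism $\alpha_f:E\to\operatorname{Der}O$, polynomial in $f$, with kernel $\Lambda f(g_0)$.

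If $f=\psi^p-a\psi$, then $f(g_0)$ is central. So along this line $\alpha_f$ extends to $G$, polynomially in $a$. At $a=0$ the extension is the given action on $O_\Theta$.

Put
$$O^\sharp=K[u,v]/(u^p,v^p),\qquad\mathfrak s=\operatorname{Der}(O\otimes O^\sharp)\supset\operatorname{Der}O.$$
Let $Y$ be the affine scheme of pairs $(f,\rho)$ with $\rho\in\operatorname{Hom}(G,\mathfrak s)$ and $\rho|_E=\alpha_f$. It contains the line just described. Let $y_0$ be the point $a=0$. By Lemma 3.3(a),(b), the map at $y_0$ has a good standard family, and it is deep.

For $\lambda\in\mathbb A^n$, put
$$f_\lambda(x)=\prod_{j\in\mathbb F_p^n}(x-j\cdot\lambda).$$
Let $\tilde Y$ be the pullback of $Y$ along $\lambda\mapsto f_\lambda$. The group $GL_n(\mathbb F_p)$ acts on $\tilde Y$ over $Y$.

**Step 2: the bracket pairing has large rank.** Let $\mathfrak w=\operatorname{Der}O^\sharp$. By (5),
$$\mathfrak s=(O\otimes Q_\Theta\otimes O^\sharp)\oplus(O\otimes\mathfrak w),$$
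with $G$ acting only on $O$. Thus $\dim H_E^2(\mathfrak s)=h'$. Let $z\ne0$ be a functional on $H^2_E(\mathfrak s)_k$. We claim that the form $z([\gamma\cup\gamma'])$ on $H^1(G,E;\mathfrak s)_k$ has rank at least $p^m-p^h$.

The algebra $\mathfrak w$ is perfect, also for $p=2$. Indeed, nonzero weight vectors are commutators, and $u\partial_u=[\partial_v,uv\partial_u]$, and similarly for $v\partial_v$. If $z$ is nonzero on the second summand, choose $\eta,\eta'\in\mathfrak w$ such that $z$ is nonzero on $H_E^2(O)\otimes[\eta,\eta']$. Restrict the form to cocycles $\gamma\otimes\eta$ and $\gamma'\otimes\eta'$, and apply Proposition 5.1.

If $z$ vanishes on the second summand, use instead
$$[a\otimes\eta,\ b\otimes q\otimes\phi]\equiv ab\otimes q\otimes\eta(\phi)\pmod{O\otimes\mathfrak w}.$$
The elements $\eta(\phi)$ span $O^\sharp$, so the same argument applies.

**Step 3: each point above $y_0$ lies on a unique component of $\tilde Y_k$, and that component dominates $\mathbb A^n$.** Write the completed local ring at such a point as $k[[\delta,w]]/J$. Here $\delta$ is a set of local coordinates on $\mathbb A^n$, and $w$ is a set of coordinates on the tangent space $H^1(G,E;\mathfrak s)_k$ of the fibre. Thus $J\subset(\delta)+\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal.

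We use the standard obstruction argument (compare [Ma, §1.6]). Let $A'\to A'/I$ be an extension of local Artin $k[[\delta]]$-algebras with $I$ killed by the maximal ideal. Consider lifting a point of $\tilde Y$ along it. The obstruction is the class in $H^2(G,E;\mathfrak s\otimes I)$ obtained by pulling back $\mathfrak s\otimes A'\to\mathfrak s\otimes A'/I$, with the splitting over $E$ given by $\alpha_f$. Its absolute class is local. By (R), a lift exists exactly when its image in $H_E^2(\mathfrak s)\otimes I$ vanishes.

Apply this to $A'=k[[\delta,w]]/(\mathfrak mJ+\mathfrak m^N)$ and $I=J/\mathfrak mJ$, with $N$ large. We get a linear map $H_E^2(\mathfrak s)_k^*\to J/\mathfrak mJ$.

This map is onto. Otherwise the universal point would lift to a quotient of $A'$ in which $I$ has nonzero image. The lift changes $w$ by elements of $I$. Such a change does not affect the values of elements of $J\subset(\delta)+\mathfrak m^2$, so the image of $I$ would be zero.

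Hence $J=(F_1,\dots,F_{h'})$, where the $F_j$ are the components of the obstruction. Let $q_j$ be the quadratic part of $F_j(0,w)$. Evaluation over $k[\epsilon,\epsilon']/(\epsilon^2,\epsilon'^2)$ shows that the polar form of $(q_j)$ is the bracket pairing, up to sign. By Step 2 and (6), every nontrivial combination of the $q_j$ has polar form of rank at least $2h'+2$.

If $h'=0$, there is nothing more to prove. Otherwise the locus where the $dq_j$ are dependent is the union of the radicals of these forms, indexed by $\mathbb P^{h'-1}$. It has codimension at least $h'+3$. So $k[w]/(q_j)$ is a complete intersection that is regular in codimension one. It is normal and connected, hence a domain.

The $q_j$ form a regular sequence, so this domain is the associated graded ring of $k[[w]]/(F_j(0,w))$. The latter is therefore a domain, and $(\delta,F)$ is a regular sequence. It follows that $k[[\delta,w]]/J$ is flat over $k[[\delta]]$. It is a domain too, since its $(\delta)$-adic graded ring is a polynomial ring over a domain. This proves the claim.

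**Step 4: all these components coincide.** Let $\Gamma$ be the group of roots of $\psi$. Then $\dim_{\mathbb F_p}\Gamma<n$. The points above $y_0$ correspond to the tuples $\lambda\in\Gamma^n$ that span $\Gamma$.

Suppose the entries other than $\lambda_j$ already span $\Gamma$. Replacing $\lambda_j$ by a variable $\mu$ gives
$$f_\lambda=\psi^p-\psi(\mu)^{p-1}\psi.$$
The line of Step 1 therefore lifts to an irreducible curve in $\tilde Y$. It passes through all tuples obtained by changing $\lambda_j$ within $\Gamma$. By Step 3, these lie on the same component.

Such moves connect any two spanning tuples. There is always a redundant entry, which can be used to permute entries and to perform basis exchanges. So a single component $\tilde Y_0$ passes through the points above $y_0$. It is stable under $GL_n(\mathbb F_p)$ and under the Galois group.

**Step 5: choosing a point.** Consider the conditions that $f$ is separable, that $\rho$ is injective on $\bar X_i$, and that the standard family of $\rho$ is good. They hold on a dense open subset of $\tilde Y_0$, by Step 3 and Lemma 3.3(c).

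By Lemma 2.1(b), this subset has a point with $\kappa\tilde y=\sigma_n\tilde y$. Its image $(f,\rho)$ is $K$-rational, and $\kappa$ fixes no nonzero root of $f$. So $\rho(E)\cong T_0\oplus\Lambda/\Lambda f$ is an anisotropic torus. ∎

## 7. Imposing the relation

Fix the family given by Proposition 6.1. Write $E\cap Z=\Lambda c$, and take $Z_*=Z$. Suppose $G$ has $\nu$ defining relators, and put $r=\nu+4$.

### A genericity condition

Let $E^\flat$ be a vector space complement to $\Lambda c$ in $E$. For $v=(s,e)\in(\bar S\times E^\flat)_k$, let $\mathcal W_v$ be the set of $\chi\in\mathcal X(k)$ with the following property. For some $\mu\in k$, the element $b=\hat\rho(s+e)+\mu$ satisfies
$$b^p=b\ \text{ in }B_\chi,\qquad(b^{p-1}-1)\,ds=0\ \text{ in }M_\chi=B_\chi\otimes_R\omega^E.\tag{7}$$
This is a constructible condition on $(v,\chi)$.

**Lemma 7.1.** *If $v$ is $K$-rational and $s\notin E$, then $\mathcal W_v$ is not dense.*

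*Proof.* Suppose it is dense, and put $x=\hat\rho(s+e)$. Then $x^p-x$ is a scalar in some $B_\chi$, so $\zeta=x^p-x$ lies in $Z$. The first equation in (7) reads
$$\mu^p-\mu+\zeta(\chi)=0.$$

Suppose this Artin–Schreier polynomial is reducible over $k(\mathcal X)$. Then it has a unique root $z\in k[\mathcal X]$ with $z(0)=0$. By uniqueness, $z$ is defined over $K$. The polynomial $z(\chi+\chi')-z(\chi)-z(\chi')$ takes values in $\mathbb F_p$, so it is zero. Thus $z\in Z$, and $x+z$ is toral. By (3), $x+z=0$. Hence $\rho(s)\in\rho(E)$, contradicting Lemma 4.5(c).

So the equation defines an irreducible finite cover of $\mathcal X$, and (7) holds on a dense open subset of this cover. For general $\chi$, it therefore holds for all $p$ values of $\mu$. Since
$$\sum_{j\in\mathbb F_p}\big((b+j)^{p-1}-1\big)=-1,$$
we get $ds=0$ in $M_\chi$ for general $\chi$. This contradicts Lemma 4.5(b),(c). ∎

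The set of $v$ for which $\mathcal W_v$ is not dense is constructible. The union of $\mathcal W_v^m$ over this set has dimension at most
$$\dim(\bar S\times E^\flat)+m(\dim\mathcal X-1).$$
Choose $m>\dim(\bar S\times E^\flat)$, divisible by $o$, with $p^m-p^h\ge h+r$. By Lemma 2.1(b), there is a point of $\mathcal U_m$ outside this union on which $\kappa$ acts as $\sigma_m$.

Its entries generate a Galois-stable group $\Theta$ with no nonzero fixed point, and
$$\Theta\not\subset\mathcal W_{(s,e)}\qquad\text{for all }s\in\bar S\setminus E,\ e\in E^\flat.\tag{8}$$

Write $E\cap Z_\Theta=\Lambda c'$, and define
$$G'=G/(c'),\qquad T=E/\Lambda c'.$$
There is an induced map $\rho':G'\to Q_\Theta$, and $T$ embeds in both algebras. The algebra $T$ is an abelian extension of $\rho(E)$ by a subtorus of $Z/Z_\Theta$. So it is an anisotropic torus, and it contains the image of $g$.

Let $X'$ be the image of $\bar X_i$. Since $\rho$ factors through $\rho'$, the space $\bar X_i$ embeds in $G'$, and $\rho'$ is injective on $X'$.

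### The new model and (S2)

Let $R'=u(G')$, with augmentation ideal $\omega'$. Since $u(T)$ is semisimple, $R'T$ is a direct summand of $R'$, and hence of $\omega'$. A cocycle with values in a $G'$-module that vanishes on $E$ descends to $G'$. Therefore
$$\omega'\cong R'T\oplus(R'\otimes_R\omega^E).$$
Define the model
$$C_2'=R'\otimes_RC_2^E,\qquad C_1'=R'T\oplus(R'\otimes_RC_1).$$
Then $H^2_{C'}(M)=H^2_E(M)$ for all $G'$-modules $M$.

Since $H^2_E$ surjects onto $H^2_C$, a good map of $G'$ that is injective on $X'$ gives a deep map of $G$. Exactness of $C$ at that map gives $Z^1_{C'}(M)=Z^1(G';M)$ for local $M$. The map
$$H^2(G';M)=\operatorname{Ext}_{R'}^1(R'\otimes_R\omega^E,M)\to H^2(G,E;M)$$
is injective, because an $R$-map from $\omega^E$ to an $R'$-module factors through $R'\otimes_R\omega^E$. So (R) gives the second exactness condition. This proves (S2).

### A good map of $G'$

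Put $O=O_\Theta$. The left radicals of the forms in Proposition 5.1 sweep out a cone of codimension at least $p^m-p^h-(h-1)>r$. We can therefore choose $\gamma_1,\dots,\gamma_r\in H^1(G,E;O)$ such that, with $\gamma_a=\sum a_j\gamma_j$,
$$\gamma_a\cup-:H^1(G,E;O)_k\to H^2_E(O)_k\quad\text{is onto for all }0\ne a\in k^r.\tag{9}$$
If $h=0$, take all $\gamma_j=0$.

Let $\Lambda^r$ have basis $y_1,\dots,y_r$. In $(O\otimes\Lambda^r)\rtimes Q_\Theta$, consider the subalgebra
$$\hat Q'=\Big(\bigoplus_jO\otimes y_j\ \oplus\ Z'\Big)\rtimes Q_\Theta,\qquad Z'=1\otimes t\Lambda^r.$$
It is closed under the $p$-map because $p$-th powers in $O$ are scalars. The subalgebra $Z'$ is central. Define $F\to\hat Q'$ on each generator $x$ by
$$x\mapsto\rho'(x)+\sum_j\gamma_j(x)\otimes y_j.$$
Modulo $Z'$ this is a finite map $\rho''$ of $G'$. So the $\nu+1$ relators of $G'$ map into $Z'$.

Let $Z_1\subset Z'$ be the saturation of the submodule they generate. Then $(\hat Q'/Z_1,Z'/Z_1)$ is a family for $G'$ with base $\rho''$. Its parameter space $\mathcal X'\subset\mathbb A^r$ has dimension at least $3$.

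**Lemma 7.2.** *This family is good.*

*Proof.* We show that $D$ has no positive-dimensional component through $0$. The argument is the familiar tangent cone argument for cohomology jump loci (compare [GL]).

Write a point of $\mathcal X'$ as $(a_1^p,\dots,a_r^p)$. Let $O(a)$ be $O_k$, with $b\otimes y_j$ acting as multiplication by $a_jb$. For $a\ne0$ this module is simple, since $O_k$ has no nonzero proper $Q_\Theta$-stable ideal.

It is the only simple module with its central character. Indeed, any such module contains an eigenvector for the abelian ideal $\bigoplus O\otimes y_j\oplus Z'$. The eigenvalues are determined by their $p$-th powers. The corresponding induced module has dimension $\dim O$, so it is $O(a)$. By right exactness, a nonzero point of $D$ therefore has $H^2_E(O(a))\ne0$.

A positive-dimensional component through $0$ would thus give a formal arc
$$a(\epsilon)=\epsilon^Nb+\cdots,\qquad N\ge1,\quad0\ne b\in k^r,$$
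such that $H^2_E(O(a(\epsilon)))$ has positive rank over $k[[\epsilon]]$. Choose a surjection from this module to $k[[\epsilon]]$. It reduces to a nonzero functional $z$ on $H_E^2(O)_k$.

Modulo $\epsilon^{N+1}$, an element $x\in G$ acts as $\rho'(x)+\epsilon^N\gamma_b(x)$. Any $\gamma\in H^1(G,E;O)_k$ is thus a cocycle modulo $\epsilon^N$. The coboundary of a lift is $\epsilon^N$ times a cochain whose reduction represents $\pm\gamma_b\cup\gamma$. Hence $z(\gamma_b\cup\gamma)=0$ for all $\gamma$, contradicting (9). ∎

### The new frame, (S1) and (S3)

Put $M=u(Q_\Theta)\otimes_R\omega^E$. The map $x\mapsto(dx,\rho'(x))$ is a finite map $\rho^\natural:G'\to M\rtimes Q_\Theta$, nilpotent over $\rho''$. So
$$\rho_0'=\rho''\times\rho^\natural$$
is good by Lemma 3.1(a). It satisfies (S1).

Lift $g_*$ to $L(S)$, and enlarge $S$ to $S'$ by adjoining this lift and sufficiently many of its iterated $p$-th powers. Since $c'\in P+\Lambda g_*$, this is a frame for $G'$. Its image lies in $\bar S+T$.

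Take $x=s+e+z\in G$, with $s\in\bar S$, $e\in E^\flat$ and $z\in\Lambda c$. Suppose $\rho^\natural(x)$ is toral. Since $d$ vanishes on $E$, this means
$$x^p=x\ \text{ in }u(Q_\Theta),\qquad(x^{p-1}-1)\,ds=0\ \text{ in }M.$$
So (7) holds at every $\chi\in\Theta$, with $\mu=z(\chi)$. By (8), $s\in E$. The image of $x$ in $G'$ is then a toral element of $T$, hence zero. This proves (S3) and completes the proof of Theorem 3.4. ∎

## 8. Proof of Theorem A

**Existence.** Suppose $K_0\subset k$ has a finite extension whose degree is not a power of $p$. Let $K$ be the union of its extensions of $p$-power degree. Since $\operatorname{Gal}(k/K_0)$ is procyclic, $K$ satisfies the hypotheses of §2.

Begin with
$$G=F,\qquad C_2=0,\qquad C_1=\omega,\qquad S=0,\qquad X=K\cdot[x_1,x_2].$$
The module $\omega$ is free. So every finite map is good, and the model is exact at every finite map. Any $\rho_0:F\to\mathfrak{gl}_2(K)$ with nonabelian image completes a stage.

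Enumerate the countable set $F$, and apply Theorem 3.4 to its elements in turn. In the direct limit every element lies in a torus, so the limit is periodic. The element $[x_1,x_2]$ is nonzero at every stage, hence nonzero in the limit. The $K_0$-subalgebra $\mathfrak g$ generated by $x_1,x_2$ is the required two-generator example.

**A simple example.** In a periodic algebra, $\operatorname{ad}y=(\operatorname{ad}y)^{p^n}$ for some $n\geq1$. Therefore
$$[y,[y,x]]=0\quad\Longrightarrow\quad[y,x]=0.\tag{10}$$
Applying this twice shows that a metabelian periodic algebra is abelian.

Let $\mathfrak g_1\neq0$ be the restricted ideal generated by $[\mathfrak g,\mathfrak g]$. By the last remark, it has no nonzero abelian quotient. It has finite codimension, so it is finitely generated by Kukin's analogue of Schreier's formula (see [BO, §2]). Its quotient by a maximal restricted ideal is finitely generated, periodic and nonabelian, and has no nonzero proper restricted ideal. It is infinite-dimensional by Premet's theorem.

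**Necessity.** Let $\mathfrak g$ be a nonabelian periodic algebra over $K_0$, and let $x$ be a noncentral element. For $\lambda\in K_0$, periodicity of $x$ and $\lambda x$ gives $\lambda^{p^n}=\lambda$ for some $n\ge1$. So $K_0$ is algebraic over $\mathbb F_p$.

Suppose all its finite extensions have $p$-power degree. The operator $\operatorname{ad}x$ generates a nonzero torus. The toral elements of this torus over $k$ form a nonzero finite $\mathbb F_p$-space, on which the Galois group acts through a $p$-group. There is a nonzero fixed vector. Hence some $a\in\mathfrak g$ satisfies $(\operatorname{ad}a)^p=\operatorname{ad}a\ne0$.

This operator is diagonalizable over $K_0$, so $[a,y]=\lambda y\ne0$ for some $y\in\mathfrak g$ and $\lambda\in\mathbb F_p$. Then $[y,[y,a]]=0$, contradicting (10). ∎
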